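\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for the defocusing half wave equation]
{Stable blow-up for the defocusing cubic half wave equation
in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

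\begin{abstract}
We prove that the defocusing cubic half wave equation on $\R^3$ blows up
in finite time for a nonempty open set of radial data. This set contains
smooth, compactly supported functions. The solution concentrates a
positive amount of energy in a shell whose radius is of order $T-t$ and
whose thickness is of order $(T-t)^3$. Its profile across the shell is a
soliton of the cubic Szeg\H{o} equation. The soliton contracts because it
radiates its mass while keeping its energy. The proof rests on a gauge
transform which turns the linearized Szeg\H{o} flow into free transport,
and on pointwise estimates along light rays. The same result holds for the
defocusing cubic semirelativistic Schr\"odinger equation.
\end{abstract}

\maketitle

\section{Introduction}
We study the Cauchy problem for the defocusing cubic half wave equation
\begin{equation}\label{eq-hw}
\begin{cases}
i\pa_t u-\sqrt{-\Delta}\,u=|u|^2u,\quad t>0,\ x\in\R^3,\\
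u(0)=u_0.
\end{cases}
\end{equation}
The wellposedness of the half wave equation on $\R^n$ with a power
nonlinearity of degree $p$ is treated in \cite{BGV}, \cite{Dinh},
\cite{FGO} and \cite{HW}. In particular, every $u_0\in H^2(\R^3)$ generates
a unique maximal solution $u\in C([0,T);H^2)$ of \eqref{eq-hw}, and higher
regularity persists. The $L^2$ norm and the positive energy
\[
E(u)=\frac12\|u\|_{\dot H^{1/2}}^2+\frac14\|u\|_{L^4}^4
\]
are conserved. The scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$
preserves the $\dot H^1$ norm, so \eqref{eq-hw} is energy supercritical.

The basic question for large data is whether the conservation laws prevent
singularities. For $p<1+2/n$, Bellazzini, Georgiev and Visciglia
\cite{BGV} used the $H^{1/2}$ bound to extend radial $H^1$ solutions
globally. Motivated by the conservation laws, Hidano and Wang \cite{HW}
lowered the radial local theory to $H^s$, $s>1/2$, for all $p<1+2/(n-1)$.
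For larger powers their global results require small data. For
\eqref{eq-hw}, they cover radial data which are small in $\dot H^1$
\cite[Remark 1.1]{HW}; see also Fujiwara, Georgiev and Ozawa \cite{FGO}.

Finite-time blow-up is known for focusing half wave equations; see
\cite{KLR}, \cite{GL} and \cite{Park}. For the defocusing cubic equation in
one dimension, where smooth solutions are global, growth of Sobolev norms
was found by G\'erard and Grellier \cite{GG12} and Pocovnicu \cite{Po13},
and infinite cascades were recently constructed by Chen \cite{Ch1},
\cite{Ch2}. To our knowledge, no smooth solution of a defocusing half wave
equation was known to blow up in finite time, for any $n$ and $p$. We show
that this happens for \eqref{eq-hw}, and that it is stable under radial
perturbations.

\begin{thm}\label{th-1}
There is a nonempty open set $\mathcal U\subset H^2_{\rm rad}(\R^3)$ such
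that, for every $u_0\in\mathcal U$, the lifespan $T$ of the solution to
\eqref{eq-hw} is finite. More precisely, there are constants $a_*,C>0$ and
$C^1$ functions $a:[0,T)\to\C\setminus\{0\}$ and
$R,\ell:[0,T)\to(0,\infty)$ with the following properties.
\begin{enumerate}
\item {\rm(Profile)} For all $t\in[0,T)$ and $x\in\R^3$,
\[
\left|\,|x|u(t,x)+\frac{2a(t)\ell(t)}{\ell(t)+i(|x|-R(t))}\right|
\le C\bigl(|x|^{2/3}+R(t)^2\bigr).
\]
\item {\rm(Rates)} As $t\to T$, with relative errors $O((T-t)^{1/6})$,
\[
R\sim T-t,\qquad \ell\sim\frac{3(T-t)^3}{2\pi a_*^4},\qquad
|a|\sim a_*,\qquad \arg a\sim-\frac{a_*^2}{T-t}.
\]
\item {\rm(Blow-up of norms)} We have
$\liminf_{t\to T}(T-t)\|u(t)\|_{L^\infty}\ge2a_*$ and
\[
\|u(t)\|_{\dot H^s}\ge C^{-1}(T-t)^{-3(s-1/2)},\qquad 1/2<s\le2.
\]
\item {\rm(Loss of energy)} As $t\to T$, $u(t)$ converges weakly in
$H^{1/2}\cap L^4$ to a limit $u_*$ with
$E(u_*)\le E(u_0)-4\pi^2a_*^2$.
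\end{enumerate}
\end{thm}

\begin{rem}
Being open, $\mathcal U$ contains functions in $C_0^\infty(\R^3)$. By
scaling, for every $s<1$ there are radial $C_0^\infty$ data, arbitrarily
small in $H^s$ and of arbitrarily small energy, which blow up in an
arbitrarily short time. Thus the smallness in $\dot H^1$ required in
\cite{HW} cannot be dropped, or replaced by smallness in a lower Sobolev
norm, even for the defocusing sign.
\end{rem}

\begin{rem}
For the defocusing supercritical Schr\"odinger equation, blow-up was
discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, after
Tao's examples for systems \cite{Tao18}. For the wave equation, see
\cite{SWZ1}, \cite{CIP} and \cite{SWZ2}. A computer-assisted construction
for the Schr\"odinger equation with $(n,p)=(3,27)$ is given in \cite{BCGS},
and stable blow-up on $\mathbb T^{12}$ for a large power is obtained in
\cite{OAI}. These works start from a self-similar or discretely
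self-similar profile, for the equation itself or for a fluid limit. The
singularity in Theorem \ref{th-1} is of a different kind. It has two length
scales, and it absorbs a positive amount of energy. Geometrically it is
closer to the collapsing rings of the focusing Schr\"odinger equation
\cite{MRS}.
\end{rem}

The proof is insensitive to a mass term.

\begin{thm}\label{th-2}
Let $m>0$. For the equation $i\pa_tu-\sqrt{m^2-\Delta}\,u=|u|^2u$ on
$\R^3$, there is a nonempty open set of data in $H^2_{\rm rad}$ whose
solutions blow up in finite time and satisfy {\rm(1)--(3)} of Theorem
\ref{th-1}.
\end{thm}

Let us describe the mechanism. At high frequency, an incoming radial wave
near $|x|=R$ is governed by the cubic Szeg\H{o} equation of G\'erard and
Grellier \cite{GG10}, with coupling constant $R^{-2}$. In one dimension
this approximation goes back to \cite{GG12} and \cite{Po13}. The solitons
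of the Szeg\H{o} equation on the line were classified by Pocovnicu
\cite{Po11}. A soliton of amplitude $a$ and width $\ell$ has mass
proportional to $|a|^2\ell$ and kinetic energy proportional to $|a|^2$. It
oscillates with frequency $\om=|a|^2/R^2$. For the defocusing sign, this
oscillation is resonant with outgoing waves of frequency $\om/2\ll1/\ell$.
These waves remove mass but almost no energy, so the soliton must contract.
The resulting law is
\begin{equation}\label{eq-law}
\dot R\approx-1,\qquad |a|\approx a_*,\qquad
\dot\ell\approx-2\pi\om^2\ell^2.
\end{equation}
It forces $\ell\approx3R^3/(2\pi a_*^4)$. Hence $\om\ell\to0$, and the
Szeg\H{o} approximation improves as the shell collapses.

Two earlier ideas are related to \eqref{eq-law}. One is radiation damping,
as in Soffer and Weinstein \cite{SW}. The other is the discovery of
G\'erard and Grellier \cite{GG20} that damping the lowest Fourier mode of
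the Szeg\H{o} equation on the circle drives a cascade to high frequencies.
Here the damping is produced by the Hamiltonian equation itself.

To justify \eqref{eq-law}, we must control perturbations during infinitely
many periods of the soliton. We multiply the solution by the inverse square
of a Blaschke factor and project onto positive frequencies. This step, in
the spirit of Tao's gauge transform for the Benjamin--Ono equation
\cite{Tao04}, annihilates the soliton and removes the large potential from
the linearized equation. (Blaschke products are also used in \cite{Ch2}.)
After subtracting the radiation and one explicit corrector, we estimate the
remainder by integration along light rays. We measure it in $C^{2/3}$
inside a shrinking ball, and in a weighted $C^{1/6}$ norm outside.

\begin{rem}
Formally, the same mechanism operates for every $p>1+2/(n-1)$, that is, in
the whole energy supercritical range. We prove this only for $n=p=3$. We
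make no claim about nonradial perturbations.
\end{rem}

Section \ref{sec-lin} contains the reduction to one dimension and the
linear tools. In Section \ref{sec-dec} we decompose the solution and state
the bootstrap assumptions. Sections \ref{sec-mod}, \ref{sec-rem} and
\ref{sec-damp} treat the modulation equations, the remainder and the law
\eqref{eq-law}, respectively. The theorems are proved in Section
\ref{sec-pf}.

\section{Linear estimates for radial half waves}\label{sec-lin}

\subsection{Reduction to a transport equation}
Let $u\in C([0,T);H^2_{\rm rad})$ solve \eqref{eq-hw}. For $x\in\R$ put
$v(t,x)=xu(t,|x|)$. The map $u\mapsto v$ identifies $H^s_{\rm rad}(\R^3)$
with the odd functions in $H^s(\R)$, and it intertwines $\sqrt{-\Delta}$
with $|\pa_x|$. Let $\Pi$ be the projection onto positive frequencies, and
set
\[
f=\Pi v,\qquad \check f(x)=f(-x),\qquad \cN(v)=|v|^2v,\qquad
L=\pa_t+\pa_x.
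\]
Then $\|u\|^2_{\dot H^s(\R^3)}=4\pi\|f\|^2_{\dot H^s(\R)}$, and
\eqref{eq-hw} becomes
\begin{equation}\label{eq-f}
iLf=\Pi F,\qquad F=x^{-2}\cN(v),\qquad v=f-\check f.
\end{equation}
We identify functions in the range of $\Pi$ with their holomorphic
extensions to the upper half plane $\C_+$. We always write $z=x+i\eta$, and
$\si=|x'-x|$ for a pair of real points $x,x'$.

\subsection{Pointwise estimates for the projection}
For bounded $G:\R\to\C$, let
\[
\cP G(z)=\frac1{2\pi i}\int_\R\frac{G(x')}{(x'-z)^2}\,dx',\qquad z\in\C_+.
\]
If $G\in L^2$, then $\cP G=(\Pi G)'$. If $G$ has a bounded holomorphic
extension to the lower half plane $\C_-$, then $\cP G=0$. We write
$G_1\equiv G_2$ when $\cP G_1=\cP G_2$.

Recall that $V\in A_1$ means that the average of $V$ over any interval
centered at $x$ is at most $CV(x)$. For $0\le\theta<1$, the weights
$(|x-x_0|+\ell)^{-\theta}$ belong to $A_1$, uniformly in $x_0\in\R$ and
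$\ell\ge0$. So do their positive linear combinations.

\begin{lem}\label{lem-P}
Let $V\in A_1$, and let $\mu(\si)$ be nondecreasing with
$\si^{-3/4}\mu(\si)$ nonincreasing. Let $\beta$ be holomorphic in $\C_-$
with $|\beta|\le1$. If, for a given $x$,
\[
|G(x')-G(x)|\le(V(x)+V(x'))\mu(\si)\quad\text{for all }x',
\]
then $\eta|\cP(\beta G)(x+i\eta)|\les V(x)\mu(\eta)$. If the hypothesis
holds with a sum of such terms, the conclusion holds with the corresponding
sum.
\end{lem}

\begin{proof}
Since $\beta\equiv0$, we may replace $G$ by $G-G(x)$. As
$\mu(\si)\le\mu(\eta)(1+\si/\eta)^{3/4}$, we get
\[
\eta|\cP(\beta G)(z)|\les\mu(\eta)\int_\R
\frac{V(x)+V(x')}{(1+\si/\eta)^{5/4}}\,\frac{dx'}\eta\les V(x)\mu(\eta).
\qedhere
\]
\end{proof}

\subsection{A continuation criterion}
We use the local energy estimate of \cite[Proposition 3.2]{HW}, with $n=3$
and $\de=1/3$. If $i\pa_t\phi-\sqrt{-\Delta}\,\phi=G$ on
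$[t_1,t_1+\tau]\times\R^3$, then
\begin{equation}\label{eq-LE}
\|\phi\|_{L^\infty L^2}+\tau^{-1/6}\||x|^{-1/3}\phi\|_{L^2L^2}
\les\|\phi(t_1)\|_{L^2}+\tau^{1/6}\||x|^{1/3}G\|_{L^2L^2}.
\end{equation}
By Duhamel's formula, any part of $G$ may be measured in $L^1L^2$ instead.

\begin{lem}\label{lem-cont}
Let $u\in C([0,t^*);H^2(\R^3))$ solve \eqref{eq-hw}, with $t^*<\infty$. If
$|u(t,x)|\le M|x|^{-1/3}$ for $t<t^*$, then $u$ extends beyond $t^*$.
\end{lem}

\begin{proof}
Integration by parts gives
$\int|\nabla u|^4\les\int|u||\nabla u|^2|\nabla^2u|$, and so
$\|\nabla u\|_{L^4}^2\les\|u\nabla^2u\|_{L^2}$. Since
$|\nabla^2\cN(u)|\les|u|^2|\nabla^2u|+|u||\nabla u|^2$, it follows that
\[
\||x|^{1/3}\nabla^2\cN(u)\|_{L^2}\les M^2\||x|^{-1/3}\nabla^2u\|_{L^2}.
\]
Let $Y$ be the left side of \eqref{eq-LE} for $\phi=\nabla^2u$, where
$t_1+\tau<t^*$. It is finite, because $\cN(u)\in L^1H^2$ on this interval.
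We obtain $Y\les\|u(t_1)\|_{H^2}+M^2\tau^{1/3}Y$. Taking $t_1$ close to
$t^*$, we see that $\|u(t)\|_{H^2}$ stays bounded as $t\to t^*$.
\end{proof}

\section{Decomposition of the solution}\label{sec-dec}

\subsection{The soliton and the gauge transform}
Let
\[
Q(y)=\frac2{1-iy},\qquad B(y)=1-Q(y)=\frac{y-i}{y+i},\qquad \beta=B^{-2}.
\]
On the real line we have $|B|=1$ and
\begin{equation}\label{eq-Q}
\begin{gathered}
|Q|^2=Q+\bar Q,\qquad \cN(Q)=Q^2+Q+\bar Q,\qquad \bar BQ=-\bar Q,\\
Q'=\tfrac i2Q^2,\qquad yQ'=\tfrac12Q^2-Q,\qquad \beta'=-i|Q|^2\beta.
\end{gathered}
\end{equation}
The functions $\bar Q$, $\bar B$ and $\beta$ have bounded holomorphic
extensions to $\C_-$. For parameters $a\in\C\setminus\{0\}$ and $R,\ell>0$,
set
\[
y=\frac{z+R}\ell,\qquad \zeta=-R+i\ell,\qquad \om=\frac{|a|^2}{R^2},\qquad
\ep=\om\ell,\qquad A=a\ep.
\]
Unless indicated otherwise, $Q$, $B$, $\beta$ and the other fixed profiles
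below are evaluated at $y$. We decompose
\begin{equation}\label{eq-orth}
f=q+w,\qquad q=aQ(y),\qquad w'(\zeta)=w''(\zeta)=0.
\end{equation}
The last two conditions will determine $a,R,\ell$ as $C^1$ functions of
$t$. Put
\[
W=w-\check w,\qquad W_0=W(-R),\qquad b=W_0/a,
\]
so that $v=q-\check q+W$. Define
\[
c=-1-\dot R,\qquad
p_1=\frac i\om\Bigl(\frac{\dot a}a+\frac{\dot\ell}\ell\Bigr),\qquad
p_2=\frac{c-i\dot\ell}{2\ep}.
\]
By \eqref{eq-Q},
\begin{equation}\label{eq-Lq}
Ly=-2\om(\re p_2-y\im p_2),\quad iLq=a\om(p_1Q+p_2Q^2),\quad
\dot\zeta-1=2\ep\bar p_2.
\end{equation}

The gauged unknown is $h=\Pi(\beta f)$. We have $\Pi(\beta q)=0$ and
$\Pi(1-\beta)=0$. Moreover, $\beta(w-w(\zeta))$ is holomorphic in $\C_+$
and vanishes at $\zeta$, by \eqref{eq-orth}. Therefore
$h=w(\zeta)+\beta(w-w(\zeta))$ and $h(\zeta)=w(\zeta)$. We can thus recover
$w$ from $h$ pointwise:
\begin{equation}\label{eq-g}
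w=h+g,\qquad g=(B^2-1)(h-h(\zeta)).
\end{equation}

\subsection{The radiation and the corrector}
Write $R_0=R(0)$. For $\tau<0$ we extend $R$, $\zeta$ and $A$ by
\[
R(\tau)=R_0-\tau,\qquad\zeta(\tau)=\zeta(0)+\tau,\qquad
A(\tau)=A(0)(1+\tau/R_0)_+.
\]
The radiation is
\begin{equation}\label{eq-rho}
\rho(t,z)=-\int_{-\infty}^tA(\tau)\frac{\dot Z(\tau)}{Z(\tau)}\,d\tau,
\qquad Z(\tau)=z-t+\tau+\zeta(\tau).
\end{equation}
It satisfies $L\rho=-A(1+\dot\zeta)/(z+\zeta)$. Next, let
\[
\Phi(y)=\frac4{(1+iy)^2}\Bigl(\log\frac{1-iy}2+\frac{1+iy}2\Bigr),\qquad
\Psi(y)=\frac12\int_0^\infty e^{-\tau/2}\Phi(y+i\tau)\,d\tau.
\]
The singularity of $\Phi$ at $y=i$ is removable. On $\overline{\C_+}$ we
have $|\Phi^{(j)}|+|\Psi^{(j)}|\les_j\jy^{-1-j}$. Also,
\begin{equation}\label{eq-Psi}
\Phi\equiv\bar Q^2\log(1-iy),\qquad \Psi-2i\Psi'=\Phi.
\end{equation}
We call $G$ \emph{symmetric} if $G(-\bar y)=\overline{G(y)}$. The functions
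$Q,B,\Phi,\Psi$ are symmetric, so $\Psi(0)$ and $\Psi(i)$ are real. We
define the corrector $\kappa$ and the remainder $r$ by
\begin{equation}\label{eq-r}
h=\rho+\kappa+r,\qquad\kappa=A\Psi(y).
\end{equation}
All four functions belong to $C_tH^2\cap C^1_tH^1$.

\subsection{Bootstrap assumptions}
Fix $\nu=1/100$. Let
\[
D_\pm(z)=|z\mp R|+\ell,\qquad D=\min(D_-,D_+),\qquad
d(x)=\bigl(|x|-R+R^2/4\bigr)_+,
\]
and
\[
\Om(x,\eta)=\eta^{2/3}+d(x)^{1/2}\eta^{1/6},\qquad
\tilde\Om(x,\eta)=\eta^{2/3}+\chi(x)d(x)^{1/2}\eta^{1/6}.
\]
Here $\chi=1$ for $x<0$, and $\chi=\min(1,d)^{3\nu}$ for $x\ge0$. Thus
$\tilde\Om\le\Om$, with a small gain on the outgoing side. Set
$\xi=2\pi|a|^4\ell/(3R^3)$.

Until the end of Section \ref{sec-damp}, we work on an interval $[0,t^*]$
on which \eqref{eq-orth} holds with $C^1$ parameters, and on which
\begin{gather}
\max\bigl(||a|-1|,\ |\xi-1|,\ |p_1-1|,\ |p_2-1|\bigr)\le10^{-2},
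\label{eq-B1}\\
\eta|r'(t,z)|\le\de\,\tilde\Om(x,\eta)\quad\text{for all }z\in\C_+.
\label{eq-B2}
\end{gather}
The constant $\de$ is small, and $R_0^\nu\le\de^2$. Implicit constants are
independent of $\de$, $R_0$ and $t^*$.

Since $\ep=3\xi R/(2\pi|a|^2)$, the assumption \eqref{eq-B1} gives
\begin{equation}\label{eq-size}
\begin{gathered}
\ell\simeq R^3,\qquad\om\simeq R^{-2},\qquad\ep\simeq|A|\simeq R,\qquad
0.9R\le c\le R,\\
|\dot A|\les R^{-1},\qquad|\dot\zeta-1|\les R.
\end{gathered}
\end{equation}
In particular $t^*\le R_0$. We also have $\jy\simeq D_-/\ell$,
$|z+\zeta|\simeq D_+$, and
\begin{equation}\label{eq-Om}
\Om(x,D_\pm)\simeq D_\pm^{2/3}+RD_\pm^{1/6}\gtrsim R^{3/2},\qquad
\Om(x,|x|)\simeq|x|^{2/3}.
\end{equation}

We use the following facts freely. The function $\Om$ is even in $x$, the
quotient $\Om(x,\eta)/\eta^{2/3}$ is nonincreasing in $\eta$, and
$\Om(x',\eta)\simeq\Om(x,\eta)$ if $|x'-x|\les\eta$. To pass from the
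derivative of a holomorphic function to its increments, we integrate along
the polygon with vertices $z$, $z+i|z'-z|$, $z'+i|z'-z|$, $z'$. For example,
$\eta|G'|\le\Om$ implies $|G(z')-G(z)|\les\Om(x,|z'-z|)$ on
$\overline{\C_+}$.

\subsection{Pointwise estimates}
We first separate the logarithmic peak of the radiation.

\begin{lem}\label{lem-rho}
Let $\rho_1=\rho+A\log(z+\zeta)$, $N=R+x_+$ and $\eta_*=\eta+(R-x)_+$. Then
\begin{align}
|\rho_1'(z)|&\les N^{1-2\ga}\eta_*^{\ga-1},\qquad 1/2\le\ga\le3/4,
\label{eq-rho1}\\
|\rho_1'(z)|&\les R_0^{1/6}\eta_*^{-5/6}(N+\eta_*)^{1/2}.\label{eq-rho2}
\end{align}
\end{lem}

\begin{proof}
The function $\re Z(\tau)$ has derivative in $[2,3]$ and equals $x-R$ at
$\tau=t$. Let $\tau_x\le t$ minimize $|\re Z|$, and put
$\theta=|\tau-\tau_x|$. Then $R(\tau_x)\simeq N$ and
$|Z(\tau)|\gtrsim\theta+\eta_*$. By \eqref{eq-size},
\[
|A(\tau)-A(\tau_x)|\les
\begin{cases}
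\min(N,R_0,\theta/N),&\theta\le R(\tau_x)/4,\\
\min(\theta,R_0),&\theta\ge R(\tau_x)/4.
\end{cases}
\]
Hence $|A(\tau)-A(\tau_x)|\les\mu(\theta)$, where $\mu(\theta)$ is either
$N^{1-2\ga}\theta^\ga$ or $R_0^{1/6}\theta^{1/6}(N+\theta)^{1/2}$. Since
$\int_{-\infty}^t\dot ZZ^{-2}\,d\tau=-1/Z(t)$, we have
\[
\rho_1'(z)=\int_{-\infty}^t(A(\tau)-A(\tau_x))\frac{\dot Z}{Z^2}\,d\tau
+\frac{A(t)-A(\tau_x)}{Z(t)}.
\]
Both terms are $O(\mu(\eta_*)/\eta_*)$.
\end{proof}

We introduce the notation
\[
K=w+A\log(z+\zeta),\qquad w_1=B^2(\Psi-\Psi(i)),\qquad
V_\ga=|x|^{1-2\ga}+RD^{-\ga}.
\]

\begin{lem}\label{lem-w}
The following estimates hold.
\begin{enumerate}
\item $|w(x')-w(x)|+|K(x')-K(x)|\les R^{-1/2}\Om(x,\si)$.
\item $|W(x)|\les\de|x|^{2/3}$. In particular, $|b|\les R^{2/3}$.
\item If $\si\le|x|/2$ and $\ga\in\{1/2,3/4\}$, then
\[
|W(x')-W(x)|\les\Om(x,\si)+\si^\ga(V_\ga(x)+V_\ga(x')).
\]
\item If $x,x'\in[0,2R]$, then
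$|K(x')-K(x)|\les R^{-1/3}\si^{2/3}+R^{3\nu}\Om(x,\si)$.
\item If $z\in\overline{\C_+}$ and $|z+R|\le R/2$, then
$w(z)=w(\zeta)+Aw_1(y)+O(R^{3/2}\jy^{2/3})$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $h=r+\rho_1-A\log(z+\zeta)+\kappa$, with
$|\kappa'|+|A/(z+\zeta)|\les R/D(z)$. By \eqref{eq-Om},
\[
R^{3/2}\frac\eta{D(z)}\les\frac\eta{D(z)}\Om(x,D(z))\le\Om(x,\eta).
\]
Together with \eqref{eq-B2}, and \eqref{eq-rho1} for $\ga=2/3$, this gives
$\eta|h'|\les R^{-1/2}\Om$. Consequently $|h(z)-h(\zeta)|\les R\jy^{2/3}$,
and \eqref{eq-g} yields
\begin{equation}\label{eq-gb}
|g|\les R\jy^{-1/3},\qquad|g'|\les\jy^{-1}|h'|+R/D_-.
\end{equation}
This proves (1). It also shows that
\begin{equation}\label{eq-gfar}
\eta(|g'|+|\kappa'|)\les R^{3/2}\Om+\eta\quad\text{where }D_-\gtrsim R.
\end{equation}

By \eqref{eq-rho2}, we have $\eta|\rho_1'|\les R_0^{1/6}\eta^{2/3}$ for
$x\le R/2$, and $\eta|\rho_1'|\les R_0^{1/6}\eta^{1/6}|z|^{1/2}$
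everywhere. Hence $r+\rho_1$ contributes $O(\de|x|^{2/3})$ to $W$. The
contribution of $\kappa+g-A\log(z+\zeta)$ is $O(R\log(1/R))$ for all $x$,
which suffices when $|x|\ge R/4$. When $|x|\le R/4$, it is
$O(R^{3/2}|x|^{2/3}+|x|)$ by \eqref{eq-gfar}. This proves (2).

For (3), the bounds above give
\[
\eta|w'|\les\Om+|x|^{1-2\ga}\eta^\ga+R\eta/D(z).
\]
We integrate this, using $\eta/D(z)\les(\eta/D(x))^\ga$ on the vertical
sides of the polygon and $D(z)\gtrsim D(x)+\si$ on the horizontal side. We
then do the same for the points $-x,-x'$.

For (4), we use $K=r+\rho_1+\kappa+g$, the bound $\chi\les R^{3\nu}$ on
$[0,2R]$, \eqref{eq-rho1} with $\ga=2/3$, and \eqref{eq-gfar}. Finally, for
$|z+R|\le R/2$ we have
\[
h(z)-h(\zeta)=A(\Psi(y)-\Psi(i))+O\bigl(\Om(x,D_-)+R^{-1/3}D_-^{2/3}\bigr).
\]
The error is $O(R^{3/2}\jy^{2/3})$, and multiplication by $B^2$ gives (5).
\end{proof}

At a given time, the last two lemmas use the bounds on $p_1,p_2$ only at
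earlier times. In particular, they hold at $t=0$ without these bounds.

\section{Modulation equations}\label{sec-mod}

\begin{lem}\label{lem-mod}
There are real absolute constants $e_1,e_2$ such that
\begin{equation}\label{eq-p}
p_1=1+2b+e_1\ep+O(R^{4/3}),\qquad p_2=1+\bar b+e_2\ep+O(R^{4/3}).
\end{equation}
Moreover, for fixed $f$, the map
$(a,R,\ell)\mapsto(w'(\zeta),w''(\zeta))$ has invertible differential.
\end{lem}

\begin{proof}
Let $\lambda_j(G)=\frac{j!}{2\pi i}\int_\R G(y)(y-i)^{-j-1}\,dy$. We
differentiate $w^{(j)}(\zeta)=0$ in time, and use \eqref{eq-f} and
\eqref{eq-Lq}. For $j=1,2$, this gives
\begin{equation}\label{eq-sys}
\lambda_j(p_1Q+p_2Q^2)=\lambda_j\Bigl(\frac F{a\om}\Bigr)
+2i\bar p_2\,\frac{\ell^{j+1}w^{(j+1)}(\zeta)}a.
\end{equation}
The matrix on the left has rows $(i/2,i)$ and $(-1/2,-3/2)$, and is
invertible. By Lemma \ref{lem-w}(5) and Cauchy's estimate,
\[
\ell^{j+1}w^{(j+1)}(\zeta)/a=\ep\lambda_{j+1}(w_1)+O(R^{3/2})=O(R).
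\]
So the real-linear system \eqref{eq-sys} for $(p_1,p_2)$ is uniformly
invertible. As $(p_1,p_2)$ is an invertible affine function of
$(\dot a,\dot R,\dot\ell)$, this proves the last assertion.

Put $k(x)=K(-x)-K(R)$. Then
\begin{equation}\label{eq-k}
\check w(x)-w(R)=k(x)-A\log(1+iy).
\end{equation}
For $|x+R|\le R/2$, parts (4) and (5) of Lemma \ref{lem-w} give
\[
W/a=b+\ep U_1+O(R^{3/2}\jy^{2/3}),\qquad U_1=w_1-w_1(0)+\log(1+iy).
\]
In this region $|W|\les R^{2/3}$, $|\check q|\les R^2$ and
$|R^2x^{-2}-1|\les D_-/R$. Therefore
\begin{equation}\label{eq-Fexp}
\frac F{a\om}=\cN(Q)+2b|Q|^2+\bar bQ^2
+\ep\bigl(2|Q|^2U_1+Q^2\bar U_1\bigr)+O(R^{4/3}).
\end{equation}
Outside this region $|y|\gtrsim R^{-2}$, while $F/(a\om)$ and the explicit
terms in \eqref{eq-Fexp} are bounded. So the outside contributes $O(R^2)$
to $\lambda_j$.

By \eqref{eq-Q}, the first three terms in \eqref{eq-Fexp} have the same
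$\lambda_j$ as $(1+2b)Q+(1+\bar b)Q^2$. We conclude first that
$p_1,p_2=1+O(R^{2/3})$. Inserting this in \eqref{eq-sys}, we get
\begin{multline*}
\lambda_j\bigl((p_1-1-2b)Q+(p_2-1-\bar b)Q^2\bigr)\\
=\ep\bigl[\lambda_j(2|Q|^2U_1+Q^2\bar U_1)+2i\lambda_{j+1}(w_1)\bigr]
+O(R^{4/3}).
\end{multline*}
If $G$ is symmetric, then $\lambda_j(G)\in i^j\R$. Since $Q$, $w_1$ and
$U_1$ are symmetric, the numbers $\lambda_j(Q)$, $\lambda_j(Q^2)$ and the
bracket all lie in $i^j\R$. This gives \eqref{eq-p} with real $e_1,e_2$.
\end{proof}

By definition, $\dot\ell/\ell=-2\om\im p_2$ and
$\frac d{dt}\log|a|=\om\im(p_1+2p_2)$. The terms containing $b$ cancel in
the second expression. Hence
\begin{equation}\label{eq-al}
\frac d{dt}|a|=O(R^{-2/3}),\qquad
\frac{\dot\ell}\ell=2\om\im b+O(R^{-2/3}).
\end{equation}
We also obtain
\begin{equation}\label{eq-osc}
|\dot\om|\les\frac\om R,\qquad
\Bigl|\frac{i\dot a}a-\om\Bigr|+\Bigl|\frac{i\dot A}A-\om\Bigr|
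+\Bigl|\frac{\dot\ell}\ell\Bigr|+\frac{|Ly+2\om|}{\jy}\les\om R^{2/3}.
\end{equation}

\section{Estimates of the remainder}\label{sec-rem}
The aim of this section is to improve \eqref{eq-B2}.

\begin{prp}\label{prp-r}
For $t\in[0,t^*]$ and $z\in\C_+$,
\[
\eta|r'(t,z)|\le\eta|r'(0,z-t)|+C\de^2\,\tilde\Om(x,\eta).
\]
\end{prp}

\subsection{The equation for the remainder}
We write $F=F_0+F_-+F_++E_1$, where
\begin{gather*}
F_0=x^{-2}\cN(W),\qquad F_+=-R^{-2}\cN(\check q),\\
F_-=R^{-2}\Bigl[\cN(q+W_0)-\cN(W_0)+2|q|^2(W-W_0)
+q^2\,\overline{(W-W_0)}\Bigr].
\end{gather*}
With $k$ as in \eqref{eq-k}, we set
\begin{gather*}
E_2=|Q|^2(Ly+2\om)(w-w(-R)),\qquad E_3=-R^{-2}a^2\bar Q^2\bar k,\\
E_4=(\beta-1)F_++\frac{iA(\dot\zeta-1)}{x+\zeta}+(\om A\Phi-iL\kappa).
\end{gather*}

\begin{lem}\label{lem-eq}
We have $iLr'=\cP\bigl(\beta(F_0+E_1+E_2)+E_3+E_4\bigr)$.
\end{lem}

\begin{proof}
By \eqref{eq-Q}, $iL\beta=\beta|Q|^2Ly$. This function and its product with
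$q$ extend to bounded holomorphic functions on $\C_-$. Also
$\beta\Pi F\equiv\beta F$. Therefore
\[
iLh\equiv\beta F+\beta|Q|^2(Ly)(w-w(-R)).
\]
The functions $\beta\cN(q+W_0)$, $\beta|Q|^2$, $\beta Q^2=\bar Q^2$,
$\check w$ and $\bar w$ extend to $\C_-$ in the same way. Hence, by
\eqref{eq-k} and \eqref{eq-Psi},
\begin{align*}
\beta F_-&\equiv2\om\beta|Q|^2(w-w(-R))
-R^{-2}a^2\bar Q^2\,\overline{(\check w-w(R))}\\
&\equiv2\om\beta|Q|^2(w-w(-R))+E_3+\om A\Phi.
\end{align*}
Finally, \eqref{eq-Q} gives
\[
F_+\equiv-\frac{2iA}{x+\zeta}=iL\rho+\frac{iA(\dot\zeta-1)}{x+\zeta}.
\]
Adding these identities and using \eqref{eq-r}, we obtain the lemma.
\end{proof}

\subsection{Estimates of the source}
We use the $A_1$ weight
\begin{equation}\label{eq-V}
V=RD_-^{\nu-1}+D_+^{-17/18}+|x|^{-2/3}+1
\gtrsim\frac{R^{1+3\nu}}{D_-}+\frac{R^{1/6}}{D_+}+|x|^{-2/3}+1.
\end{equation}
Note that $R^{1+3\nu}\ge R^{7/6}$.

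\begin{lem}\label{lem-src}
For $z\in\C_+$ with $x\ne0$,
\[
\eta|Lr'(z)|\les V(x)\Om(x,\eta)
+\de^2|x|^{-2/3}\min_{\ga\in\{1/2,3/4\}}\eta^\ga V_\ga(x).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem-w}(2), $F_0$ is bounded. We use this when $\si>|x|/2$,
and Lemma \ref{lem-w}(2), (3) otherwise. For all $x'$ we get
\[
|F_0(x')-F_0(x)|\les|x|^{-2/3}\Om(x,\si)
+\de^2|x|^{-2/3}\si^\ga(V_\ga(x)+V_\ga(x')).
\]
Since $V_\ga\in A_1$, Lemma \ref{lem-P} gives the required bound for
$\cP(\beta F_0)$.

By the same lemma, it remains to prove
\[
|E_j(x')-E_j(x)|\les(V(x)+V(x'))\Om(x,\si),\qquad1\le j\le4.
\]
It suffices to find a $1$-Lipschitz function $\Lambda\ge0$ such that
\begin{equation}\label{eq-crit}
\begin{aligned}
|E_j(x)|&\les V(x)\Om(x,\Lambda(x)),\\
|E_j(x')-E_j(x)|&\les V(x)\Om(x,\si)\quad\text{for }\si\le\Lambda(x)/2.
\end{aligned}
\end{equation}
Indeed, if $\si>\Lambda(x)/2$, then $\Lambda(x),\Lambda(x')\le3\si$, and we
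apply the first bound at both points. Increments of smooth factors are
handled by the inequality $(\si/\Lambda)\Om(x,\Lambda)\le\Om(x,\si)$, valid
for $\si\le\Lambda$.

\emph{The term $E_4$.} Take $\Lambda=D$. By \eqref{eq-Psi},
\[
iL\kappa-\om A\Phi=(i\dot A-\om A)\Psi+iA(Ly+2\om)\Psi'.
\]
We use \eqref{eq-osc} for this term. For the other two we use
\eqref{eq-size} and the fact that $\max(D_-,D_+)\ge R$. The result is
\[
|E_4|+D|\pa_xE_4|\les\frac{R^{8/3}}{D_-}+\frac{R^2}{D_+}\les R^{3/2}V.
\]
In view of \eqref{eq-Om}, this gives \eqref{eq-crit}.

\emph{The term $E_2$.} Take $\Lambda=D_-$. By \eqref{eq-osc}, the
coefficient $|Q|^2(Ly+2\om)$ and its image under $D_-\pa_x$ are
$O(R^{5/3}/D_-)$. So Lemma \ref{lem-w}(1) gives \eqref{eq-crit}, with
$R^{7/6}/D_-$ in place of $V$.

\emph{The term $E_3$.} Take $\Lambda=D_-$. We claim that
\begin{equation}\label{eq-kb}
|k(x')-k(x)|\les R^{3\nu}\jy\,\Om(x,\si)\quad\text{for }\si\le D_-(x).
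\end{equation}
If $\jy\ge R^{-2/3}$, this follows from Lemma \ref{lem-w}(1). Otherwise
$D_-\les R^{7/3}$, so that $d(x)\simeq R^2$ and
$R^{-1/3}\si^{2/3}\les R^{1/6}\jy^{1/2}\Om(x,\si)$. Then \eqref{eq-kb}
follows from Lemma \ref{lem-w}(4). The coefficient of $\bar k$ in $E_3$ and
its image under $D_-\pa_x$ are $O(R\jy^{-1}/D_-)$. Since $k(-R)=0$, we get
\eqref{eq-crit}, with $R^{1+3\nu}/D_-$ in place of $V$.

\emph{The term $E_1$.} Take $\Lambda=\min(D,|x|)$. We write
$E_1(x)=\Gamma(x,W(x))$, where
\[
\Gamma(x,W)=x^{-2}\bigl[\cN(q-\check q+W)-\cN(W)\bigr]-F_--F_+.
\]
Here $W_0$ is fixed and $W$ is regarded as an independent variable. By
Lemma \ref{lem-w}(1), (2), we may restrict it to the convex set
\[
|W|\les|x|^{2/3},\qquad|W-W_0|\les R^{-1/2}\Om(x,D_-).
\]
By Lemma \ref{lem-w}(1) and the mean value theorem, \eqref{eq-crit} follows
from
\begin{equation}\label{eq-Gam}
|\Gamma|+\Lambda|\pa_x\Gamma|\les V\Om(x,\Lambda),\qquad
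|\nabla_W\Gamma|\les R^{1/2}V.
\end{equation}
We check this in three regions. The bounds used below for $q$, $\check q$,
$q-\check q$, $x^{-2}$ and $x^{-2}-R^{-2}$ are preserved by $\Lambda\pa_x$.
So $\Lambda\pa_x\Gamma$ obeys the same estimates as $\Gamma$.

(a) Let $|x+R|\le R/2$. Here $\Lambda\simeq D_-$,
$|\check q|\les R^2\les|q|\simeq R^3/D_-$ and
$|x^{-2}-R^{-2}|\les D_-/R^3$. If we replace $x^{-2}$ by $R^{-2}$ and
$\check q$ by $0$, then $\Gamma$ changes by $O((|q|+R^{2/3})^2)$, and
$\nabla_W\Gamma$ changes by $O(|q|+R^{2/3})$. What remains is
\[
R^{-2}\bigl[2q(|W|^2-|W_0|^2)+\bar q(W^2-W_0^2)\bigr].
\]
Altogether, $|\Gamma|\les R^{7/6}\Om(x,D_-)/D_-$ and
$|\nabla_W\Gamma|\les R^{5/3}/D_-$. This gives \eqref{eq-Gam}.

Outside the region (a) we have $|F_-|\les R^{4/3}$ and
$|\nabla_WF_-|\les R^2$.

(b) Let $|x-R|\le R/2$. Here $\Lambda\simeq D_+$,
$|q|\les R^2\les|\check q|\simeq R^3/D_+$ and
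$|x^{-2}-R^{-2}|\les D_+/R^3$. Thus
$x^{-2}\cN(q-\check q)-F_+=O(|\check q|^2)$. The terms of $\Gamma+F_-$ which
contain $W$ are $O(R^{-2}|\check q||W|)$. Hence $|\Gamma|\les R^{5/3}/D_+$
and $|\nabla_W\Gamma|\les R/D_+$. By \eqref{eq-Om} and \eqref{eq-V}, this
gives \eqref{eq-Gam}.

(c) Let $|x|\le R/2$ or $|x|\ge3R/2$. Here $\Lambda\simeq|x|$ and
$V\Om(x,\Lambda)\gtrsim1$. We have $|F_+|\les R^4$ and
$|q-\check q|\les R\min(|x|,R)\le R|x|^{2/3}$. Hence $|\Gamma|\les1$ and
$|\nabla_W\Gamma|\les R|x|^{-2/3}+R^2$. This gives \eqref{eq-Gam} again.
\end{proof}

\subsection{Proof of Proposition \ref{prp-r}}
We integrate Lemma \ref{lem-src} along the ray $x(\tau)=x-t+\tau$,
$0\le\tau\le t$, with $\eta$ fixed. All weights are evaluated at
$(\tau,x(\tau))$. By \eqref{eq-size},
\[
\frac d{d\tau}\bigl(R-R^2/4\bigr)=-(1+c)(1-R/2)\le-1.
\]
So $d$ is nondecreasing along the ray.

The quantity $x(\tau)+R(\tau)$ has derivative $-c\simeq-R$, and its total
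variation is $O(R_0^2)$. Using it as the variable of integration, we get
$\int RD_-^{\nu-1}d\tau\les R_0^{2\nu}$. The quantities $x(\tau)$ and
$x(\tau)-R(\tau)$ have derivative at least $1$. So the integral of the
other three terms of $V$ over an interval $J\subset[0,t]$ is
$O(|J|^{1/18})$. Thus $\int_0^tV\,d\tau\les R_0^\nu$. For $x<0$, this proves
\begin{equation}\label{eq-ray}
\int_0^tV\Om\,d\tau\les R_0^\nu\,\tilde\Om(x,\eta),
\end{equation}
where the right side is evaluated at time $t$.

Let $x\ge0$, and let $J$ be the interval on which $d>0$. Since $d$ is
nondecreasing and vanishes at the origin, we have $x(\tau)>0$ on $J$. Hence
$\dot d\ge2$ and $RD_-^{\nu-1}\le1$ on $J$. It follows that
$|J|\le\min(d(x),R_0)$. As $4\nu<1/18$, we get
$\int_JV\,d\tau\les|J|^{1/18}\le R_0^\nu\chi(x)$. So \eqref{eq-ray} holds
for $x\ge0$ as well.

It remains to integrate the second term in Lemma \ref{lem-src}. For
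$n\in2^{\mathbb Z}$, let $J_n$ be the set of times with
$n\le|x(\tau)|<2n$, so that $|J_n|\le2n$. At times in $J_n$ with
$R\notin[n/2,4n]$, we have $D\gtrsim R+n$, and hence
$V_\ga\les n^{1-2\ga}$. The times with $R\in[n/2,4n]$ form an interval of
length $O(n)$. On this interval $x(\tau)\pm R(\tau)$ are monotone with speed
$\gtrsim n$, so the integral of $RD^{-\ga}$ is $O(n^{2-2\ga})$. In total,
\[
\int_{J_n}|x(\tau)|^{-2/3}V_\ga\,d\tau\les n^{4/3-2\ga}.
\]
The second term therefore contributes at most
\[
C\de^2\sum_n\min\bigl(\eta^{1/2}n^{1/3},\ \eta^{3/4}n^{-1/6}\bigr)
\les\de^2\eta^{2/3}.
\]
Since $R_0^\nu\le\de^2$, the proposition follows. \qed

\section{Radiation damping}\label{sec-damp}
So far we know only that $|b|\les R^{2/3}$, whereas the damping in
\eqref{eq-law} comes from a part of $b$ of size $R$. We show that the
larger part averages out over one period of the soliton.

\begin{lem}\label{lem-avg}
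Let $I=[t_1,t_1+2\pi/\om(t_1)]\subset[0,t^*]$ and $t_1\ge R_0^{8/5}$. Then
\[
\int_I\frac{\dot\ell}\ell\,dt=-4\pi^2\ep(t_1)+O\bigl(R(t_1)^{7/6}\bigr).
\]
\end{lem}

\begin{proof}
Put $R_1=R(t_1)$ and $t_2=t_1-R_1^{8/5}\ge0$. Then $|I|\le7R_1^2$, and
$R\simeq R_1$ on $[t_2,t_1]\cup I$. For $t\in I$, we split the integral
\eqref{eq-rho} at $\tau=t_2$:
\[
\rho=\rho_{\rm old}+\rho_{\rm new},\qquad
\rho_{\rm old}(t,z)=\rho(t_2,z-t+t_2).
\]
We have $g(-R)=0$, and $g(R)=O(R^{5/3})$ by \eqref{eq-gb}. Also
$\kappa(R)=O(R^3)$ and $\rho_{\rm new}(-R)=O(R^{8/5})$. Hence
\begin{equation}\label{eq-ab}
ab=A\Psi(0)-\rho_{\rm new}(R)
-\bigl[r+\rho_{\rm old}\bigr]_{x=-R}^{x=R}+O(R^{8/5}).
\end{equation}

We first show that the bracket is constant on $I$, up to $O(R^{7/6})$. The
points $\pm R(t)-t+t_2$ lie to the left of $R(t_2)$, at a distance between
$R_1^{8/5}$ and $CR_1$. There $|\rho'(t_2,\cdot)|\les R^{-5/6}$, by
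\eqref{eq-rho2}. These points move by $O(R^2)$ during $I$, which proves the
claim for $\rho_{\rm old}$.

For $r$, we use the contour
$\mathcal C=\{x+i(R_1-|x|):|x|\le R_1-30R_1^2\}$. By \eqref{eq-B2},
\[
r(t,R)-r(t,-R)=\int_{\mathcal C}r'(t,z+t-t_1)\,dz+O(R^{4/3}).
\]
On the translated contour we have $D(x)\ge\eta/2\gtrsim R^2$ and
$d(x)\les\eta$. So Lemma \ref{lem-src} gives
$|Lr'|\les\eta^{-4/3}+|x|^{-2/3}\eta^{-1/2}$ there. The time derivative of
the contour integral is therefore $O(R^{-2/3})$, and its variation on $I$
is $O(R^{4/3})$.

Next we compute $\rho_{\rm new}(R)$. Let $z=R(t)$ and
$0\le\theta\le t-t_2$. By \eqref{eq-osc} and \eqref{eq-size},
\begin{gather*}
A(t-\theta)=A(t)e^{i\om(t)\theta}\bigl(1+O(R^{1/5})\bigr),\\
Z(t-\theta)=-2\theta+i\ell(t)+O(R\theta),\qquad\dot Z=2+O(R).
\end{gather*}
Consequently
\[
\frac{\rho_{\rm new}(R)}a
=\ep\int_0^{t-t_2}\frac{e^{i\om\theta}}{\theta-i\ell/2}\,d\theta
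+O\bigl(R^{6/5}\log(1/R)\bigr).
\]
Integration by parts shows that extending this integral to infinity changes
it by $O(R^{2/5})$. Moreover,
\[
\im\int_0^\infty\frac{e^{i\om\theta}}{\theta-i\ell/2}\,d\theta
=\int_0^\infty\frac{\theta\sin\om\theta+(\ell/2)\cos\om\theta}
{\theta^2+\ell^2/4}\,d\theta=\pi e^{-\ep/2}.
\]
Since $\Psi(0)$ is real, \eqref{eq-ab} now gives
\[
\im b=-\pi\ep+\im(C_I/a)+O(R^{7/6})\quad\text{on }I,
\]
with a constant $C_I$. We have $|C_I|\les R^{2/3}$ by \eqref{eq-ab},
because $|b|\les R^{2/3}$ and $|\rho_{\rm new}(R)|\les R\log(1/R)$.

By \eqref{eq-osc}, the functions $\om$, $\ep$ and
$a(t)e^{i\om(t_1)(t-t_1)}$ are constant on $I$ up to relative errors
$O(R^{2/3})$. In particular $\int_I\om a^{-1}dt=O(R^{2/3})$. The lemma
follows by integrating \eqref{eq-al}.
\end{proof}

\begin{prp}\label{prp-xi}
If $|\xi(0)-1|\le R_0$, then $|\xi-1|\les R^{1/6}$ on $[0,t^*]$.
\end{prp}

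\begin{proof}
By \eqref{eq-al} we have $|\dot\xi|\les R^{-4/3}$. So $\xi$ changes by
$O(R_0^{4/15})$ for $0\le t\le R_0^{8/5}$, and by $O(R^{2/3})$ during any
one period. Let $t_1=R_0^{8/5}$ and $t_{j+1}=t_j+2\pi/\om(t_j)$, as long as
these times lie in $[0,t^*]$. We use the subscript $j$ for values at $t_j$,
and put $\theta_j=6\pi R_j/|a_j|^2$. Then $4\pi^2\ep_j=\theta_j\xi_j$ and
$R_{j+1}/R_j=1-\theta_j/3+O(R_j^2)$. By Lemma \ref{lem-avg} and
\eqref{eq-al},
\[
\log\xi_{j+1}-\log\xi_j=\theta_j(1-\xi_j)+O(R_j^{7/6}).
\]
It follows that
\[
|\xi_{j+1}-1|\le\bigl(1-\tfrac34\theta_j\bigr)|\xi_j-1|
+C\theta_jR_j^{1/6}.
\]
Since $R_{j+1}^{1/6}\ge(1-\frac14\theta_j)R_j^{1/6}$, induction gives
$|\xi_j-1|\les R_j^{1/6}$.
\end{proof}

\section{Proof of Theorems \ref{th-1} and \ref{th-2}}\label{sec-pf}

\subsection{The initial data}
Fix $\de$ small, and then $R_0$ with $R_0^\nu<\de^2$. Take the initial
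parameters $a=1$, $R=R_0$ and $\ell=3R_0^3/(2\pi)$. They determine
$h_0=\rho(0)+\kappa(0)$. Set
\[
f_0=q+h_0(\zeta)+B^2(h_0-h_0(\zeta)).
\]
This function lies in $\Pi H^2(\R)$, so it corresponds to an element of
$H^2_{\rm rad}(\R^3)$. It satisfies \eqref{eq-orth}, with $r(0)=0$.

Let $\mathcal U$ be a small ball around this element. Lemma \ref{lem-mod}
holds at $t=0$ without any assumption on $p_1,p_2$. So the implicit
function theorem gives, for every $u_0\in\mathcal U$, parameters satisfying
\eqref{eq-orth} which depend continuously on $u_0$. By the
Cauchy--Schwarz inequality in frequency,
\begin{equation}\label{eq-emb}
\sup_{z\in\C_+}\eta^{1/3}|r'(z)|\les\|r\|_{H^2(\R)}.
\end{equation}
We again write $R_0$ for $R(0)$. If $\mathcal U$ is small enough, then
\begin{equation}\label{eq-init}
||a(0)|-1|+|\xi(0)-1|\le R_0,\qquad\eta|r'(0,z)|\le\de^2\eta^{2/3}.
\end{equation}

\subsection{Proof of Theorem \ref{th-1}}
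Let $u_0\in\mathcal U$. The implicit function theorem extends the
parameters as $C^1$ functions for a short time. By \eqref{eq-init} and
Lemma \ref{lem-mod}, the assumptions \eqref{eq-B1} and \eqref{eq-B2} hold
with smaller constants at $t=0$. The quantities in \eqref{eq-B1} are
continuous in $t$. So is $\sup_z\eta|r'|/\tilde\Om$. Indeed,
$t\mapsto\eta^{1/3}r'$ is continuous with values in $C_0(\C_+)$, by
\eqref{eq-emb} and density, and $\eta^{2/3}/\tilde\Om$ is bounded and
jointly continuous.

Let $T_*$ be the supremum of the times $t^*<T$ such that the parameters
exist and \eqref{eq-B1}, \eqref{eq-B2} hold on $[0,t^*]$. Then
$0<T_*\le R_0$. On $[0,T_*)$, Lemma \ref{lem-mod}, \eqref{eq-al} and
Propositions \ref{prp-r} and \ref{prp-xi} give
\begin{gather*}
|p_1-1|+|p_2-1|\les R^{2/3},\qquad||a|-1|\les R_0^{1/3},\\
|\xi-1|\les R^{1/6},\qquad\eta|r'|\les\de^2\tilde\Om.
\end{gather*}
For small $\de$, these bounds improve \eqref{eq-B1} and \eqref{eq-B2} by a
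factor of $2$.

Suppose that $R$ stays bounded away from $0$ on $[0,T_*)$. Then
$|v|\le M|x|^{2/3}$ for some $M$, by Lemma \ref{lem-w}(2). So $T>T_*$, by
Lemma \ref{lem-cont}. The parameters have bounded derivatives, hence limits
at $T_*$. The system \eqref{eq-sys} is still invertible at $T_*$, so the
parameters extend beyond $T_*$. By continuity, so do \eqref{eq-B1} and
\eqref{eq-B2}. This contradicts the definition of $T_*$. Therefore
$R(t)\to0$ as $t\to T_*$.

For $x\ge0$ we have $v=-\check q+q+W$, with $|q|\les R^2$ and
$|W|\les x^{2/3}$. This is assertion (1). It shows that
$\|u(t)\|_{L^\infty}\ge(2|a|-CR^{2/3})/R\to\infty$. Hence $T=T_*<\infty$.

Assertion (2) follows from $\dot R=-1+O(R)$, \eqref{eq-al}, \eqref{eq-osc}
and Proposition \ref{prp-xi}. For the Sobolev bounds in (3), we use
\eqref{eq-orth} and the Cauchy--Schwarz inequality in frequency:
\[
\frac{|a|}{2\ell^2}=|f''(\zeta)|\les\ell^{s-5/2}\|f\|_{\dot H^s}.
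\]

Finally, $u(t)$ is bounded in $H^{1/2}\cap L^4$, and $\pa_tu$ is bounded in
$H^{-1/2}+L^{4/3}$. So the weak limit $u_*$ exists. Since $q\to0$ in $L^2$,
the functions $w$ and $f$ have the same weak limit. The $\dot H^{1/2}$
inner product of $w$ and $q$ is a multiple of $w'(\zeta)=0$, and
$\|q\|_{\dot H^{1/2}}^2=2\pi|a|^2$. Thus
\[
E(u_0)=4\pi^2|a|^2+2\pi\|w\|_{\dot H^{1/2}}^2+\tfrac14\|u\|_{L^4}^4.
\]
Weak lower semicontinuity gives (4). \qed

\subsection{Proof of Theorem \ref{th-2}}
The scaling changes $m$ to $\lambda m$ and preserves the form of
(1)--(3). So we may fix $\mathcal U$ as above and take $m\in(0,1]$ as small
as we wish. The equation \eqref{eq-f} becomes
\[
iLf=\Pi(F+S),\qquad S=\bigl(\sqrt{m^2-\pa_x^2}-|\pa_x|\bigr)v,
\]
and $\|S\|_{H^{3/2}}\le m\|v\|_{H^{1/2}}$. The conservation laws bound
$\|v\|_{H^{1/2}}$ uniformly in $t$, $m$ and $u_0\in\mathcal U$. Hence, for
small $m$,
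\[
|S|\le1,\qquad|S(x')-S(x)|\le\si^{2/3}.
\]

The term $S$ enters the proof at three places. In \eqref{eq-sys} it
contributes $O(R^2)$, so Lemma \ref{lem-mod} is unchanged. In Lemma
\ref{lem-eq} it adds $\cP(\beta S)$. This obeys the bound of Lemma
\ref{lem-src}, by Lemma \ref{lem-P} and $V\ge1$. In Lemma \ref{lem-cont} it
adds a source whose $L^1L^2$ norm is at most $m\tau Y$, which is absorbed
for small $\tau$. The rest of the proof of (1)--(3) applies without change.
\qed

\begin{thebibliography}{99}

\bibitem{BGV} J.~Bellazzini, V.~Georgiev and N.~Visciglia,
\emph{Long time dynamics for semi-relativistic NLS and half wave in
arbitrary dimension}, Math. Ann. 371 (2018); arXiv:1611.04823.

\bibitem{BCGS} K.~Buck, A.~Carballeira, J.~G\'omez-Serrano and J.~Shi,
\emph{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger
equations in dimensions three, four and five}, arXiv:2609.23685.

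\bibitem{CIP} M.~Cadiot, A.~D.~Ionescu and S.~Palasek,
\emph{Finite-time blow-up for the real-valued defocusing
energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{Ch1} X.~Chen, \emph{Infinite cascades for the cubic nonlinear
half-wave equation on the line}, arXiv:2609.27813.

\bibitem{Ch2} X.~Chen, \emph{Infinite cascades for the defocusing cubic
half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{Dinh} V.~D.~Dinh, \emph{On the Cauchy problem for the nonlinear
semi-relativistic equation in Sobolev spaces}, Discrete Contin. Dyn. Syst.
38 (2018).

\bibitem{FGO} K.~Fujiwara, V.~Georgiev and T.~Ozawa, \emph{On global
well-posedness for nonlinear semirelativistic equations in some scaling
subcritical and critical cases}, arXiv:1611.09674.

\bibitem{GL} V.~Georgiev and Y.~Li, \emph{Blowup dynamics for mass critical
half-wave equation in 3D}, arXiv:2009.14789.

\bibitem{GG10} P.~G\'erard and S.~Grellier, \emph{The cubic Szeg\H{o}
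equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem{GG12} P.~G\'erard and S.~Grellier, \emph{Effective integrable
dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012);
arXiv:1110.5719.

\bibitem{GG20} P.~G\'erard and S.~Grellier, \emph{On a damped Szeg\H{o}
equation (with an appendix in collaboration with Christian Klein)},
arXiv:1912.10933.

\bibitem{HW} K.~Hidano and C.~Wang, \emph{Fractional derivatives of
composite functions and the Cauchy problem for the nonlinear half wave
equation}, Selecta Math. 25 (2019); arXiv:1707.08319.

\bibitem{KLR} J.~Krieger, E.~Lenzmann and P.~Rapha\"el,
\emph{Nondispersive solutions to the $L^2$-critical half-wave equation},
Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel,
\emph{On blow up for the energy super critical defocusing nonlinear
Schr\"odinger equations}, Invent. Math. 227 (2022); arXiv:1912.11005.

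\bibitem{MRS} F.~Merle, P.~Rapha\"el and J.~Szeftel, \emph{On collapsing
ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger
equation}, Duke Math. J. 163 (2014).

\bibitem{OAI} OpenAI, \emph{Stable self-similar blowup for a supercritical
defocusing Schr\"odinger equation on the torus}, preprint (2026),
\url{https://github.com/openai/math}.

\bibitem{Park} J.~Park, \emph{Finite-time blow-up for the mass-critical
half-wave equation with negative energy}, arXiv:2607.28194.

\bibitem{Po11} O.~Pocovnicu, \emph{Traveling waves for the cubic Szeg\H{o}
equation on the real line}, Anal. PDE 4 (2011); arXiv:1001.4037.

\bibitem{Po13} O.~Pocovnicu, \emph{First and second order approximations
for a nonlinear wave equation}, J. Dynam. Differential Equations 25 (2013).

\bibitem{SWZ1} F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the
supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.

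\bibitem{SWZ2} F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the
supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{SW} A.~Soffer and M.~I.~Weinstein, \emph{Resonances, radiation
damping and instability in Hamiltonian nonlinear wave equations}, Invent.
Math. 136 (1999).

\bibitem{Tao04} T.~Tao, \emph{Global well-posedness of the Benjamin--Ono
equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. 1 (2004).

\bibitem{Tao18} T.~Tao, \emph{Finite time blowup for a supercritical
defocusing nonlinear Schr\"odinger system}, Anal. PDE 11 (2018);
arXiv:1612.00526.

\end{thebibliography}
\end{document}
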